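\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
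\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[The General Hodge Conjecture for Quaternionic Prym Varieties]{The General Hodge Conjecture for Quaternionic Prym Varieties and for Powers of \'Etale Covers of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An abelian variety of Type III can carry a sub-Hodge structure $M$ whose Tate twist $M(1)$ is effective but occurs in the cohomology of no abelian variety. These structures were found by Abdulali, and they escape the method that deduces the General Hodge Conjecture from the Hodge Conjecture for abelian varieties. We prove that on quaternionic Prym varieties they are supported on a divisor, so that $M(1)$ comes from geometry. We deduce the General Hodge Conjecture for all powers of a very general quaternionic Prym variety of dimension $4g-4$, for every $g\ge4$. More generally, we prove it for all powers of an \'etale Galois cover, with supersolvable group $G$, of a very general curve of genus greater than $\max(3,|G|)$, and for all powers of its Jacobian. The main step is the construction of a Clifford module from the intersection cohomology of a theta divisor.
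\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A cohomology class on a smooth complex projective variety has \emph{coniveau} at least $c$ if it vanishes outside a Zariski-closed subset of codimension $c$. The General Hodge Conjecture, as formulated by Grothendieck \cite{groth}, predicts that a rational sub-Hodge structure has coniveau at least $c$ whenever all of its Hodge types $(p,q)$ satisfy $p,q\ge c$. In degree $2c$ this is the Hodge Conjecture.

For an abelian variety $A$, the usual approach is to find the appropriate Tate twist of each sub-Hodge structure inside the cohomology of a second abelian variety $A'$, and then to apply the Hodge Conjecture to $A\times A'$. When every effective Tate twist can be found in this way, $A$ is said to be \emph{dominated} by abelian varieties. This is the method of Hazama \cite{hazama} and Abdulali \cite{abd97}. Flapan \cite[Section 13]{flapan} combined it with her computation of Hodge groups to prove the General Hodge Conjecture for powers of simple abelian varieties of dimension $2p$, with $p$ an odd prime, of Type I or II in Albert's classification. There has been great progress on the Hodge Conjecture itself. Markman's work \cite{markman} settles it for abelian varieties of dimension at most five. The preprint \cite{openai} proves it for abelian varieties of CM type, which are dominated, and deduces the General Hodge Conjecture for them.

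Domination can fail, however, and then algebraic cycles on abelian varieties no longer suffice for this approach. Suppose that $A$ has dimension $2m$ and that its endomorphism algebra is a definite quaternion algebra over $\Q$, so that $A$ is of Type III. Then $H^1(A,\CC)=W\oplus W$, where $W$ is an orthogonal space of dimension $2m$, and generically the Hodge group is a form of $SO(W)$. Under this group
\[
\ext^mW=\ext^m_+W\oplus\ext^m_-W .
\]
When $m$ is even, the second summand has no part of type $(m,0)$ or $(0,m)$. Abdulali \cite[Theorem 5.5]{abd02} showed that for $m\ge6$ it can give rise to a rational sub-Hodge structure $M\subset H^m(A,\Q)$ such that $M(1)$ is effective but occurs in no abelian variety. He called these Hodge structures \emph{extraordinary}. The General Hodge Conjecture requires them to be supported on a divisor. Vial's theorem on Lefschetz subrepresentations \cite{vial} does not apply, because the full group $O(W)$ exchanges the two summands. To our knowledge, no extraordinary Hodge structure was known to be supported on a divisor.

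In this paper we construct such divisors. Let $\pi\colon\tC\to C$ be an \'etale double cover of a curve of genus $g\ge4$, and let $\cM$ be a rank one local system of finite order on $\tC$ such that $\pi_*\cM$ has trivial determinant. Then $W=H^1(\tC,\cM)$ is orthogonal with $m=2g-2$. Theorem \ref{support} says that, for every such cover, $\ext^m_-W$ vanishes outside an explicit proper closed subset of $\tC^m$. The corresponding abelian varieties include the quaternionic Prym varieties, whose Hodge classes were studied by van Geemen and Verra \cite{vgv}.

Our main result, Theorem \ref{main}, draws the consequences for all powers. In particular, \emph{if $G$ is a finite supersolvable group and $X$ is a connected \'etale $G$-cover of a very general curve of genus $g>\max(3,|G|)$, then the General Hodge Conjecture holds, in every degree and coniveau, for all powers of $X$ and of its Jacobian.} The bound $g\ge4$ is enough if the cover is trivial over one handle. The theorem also applies to further groups, such as the symmetric groups and the groups of odd order. For each even $m\ge6$ we obtain simple abelian varieties of Type III and dimension $2m$ that are not dominated by abelian varieties and all of whose powers satisfy the General Hodge Conjecture (Corollaries \ref{typeiii} and \ref{extraordinary}). This includes dimension $12$, the smallest in Abdulali's construction.

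The method is limited to abelian varieties that come from covers of curves. For the quaternion group they depend on at most $3g-3$ parameters, in a moduli space of dimension $(g-1)(2g-3)$. We do not prove the conjecture for the very general abelian variety of Type III, nor for covers with a group such as $SL(2,\mathbb{F}_3)$, which has a primitive symplectic representation.

The idea of the proof is as follows. The line bundles on $\tC$ with a suitable norm form two translates of the Prym variety, of dimension $n=m/2$. We place a perverse sheaf $\cS_0$ on the first, and a perverse sheaf $\cS_1$ on the theta divisor $Z_1$ of the second. Translation by the divisors $x-\iota x$, where $\iota$ is the covering involution, makes $W$ act on the cohomology of $\cS_0\oplus\cS_1$. We prove that this action satisfies the Clifford relations. Consequently $\ext^m_-W$ appears among the matrix coefficients of $m$ successive multiplications on the cohomology of $\cS_1$. These coefficients are supported where $n+1$ translates of $Z_1$ have a common point, and $n+1$ general translates of a divisor in an $n$-fold have none.

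The sheaves $\cS_0$ and $\cS_1$ are modelled on the two halves of Lysenko's theta sheaf \cite{lys06}. The expectation that periods of this kind are spinors for the cohomology of a symplectic local system comes from the geometric Langlands program \cite{lys08,bzsv}, and Clifford relations among Hecke operators on periods are studied in \cite{liuwang}. The theta divisors that we use were studied by Kanev \cite{kanev}, and the varieties of divisors above them by Beauville \cite{beauville}. We prove directly what we need from this circle of ideas, and we use neither \cite{markman} nor \cite{openai}. The algebraicity of the relevant Hodge classes rests on a construction of Schoen \cite{schoen}.

Sections \ref{background} and \ref{covers} contain background and the representation theory of an \'etale cover. Sections \ref{theta}--\ref{clifford} construct the Clifford module, and Section \ref{coniveauiii} uses it to find the support of $\ext^m_-W$. Section \ref{hodgegroups} treats Hodge classes and Hodge groups. The main results are proved in Section \ref{mainresults} and applied to abelian varieties of Type III in Section \ref{applications}.

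\section{Background on Coniveau and Hodge Groups}\label{background}

\subsection{The Coniveau Filtration}

For a smooth projective variety $X$, write $N^cH^k(X,\Q)$ for the space of classes of coniveau at least $c$. Its complexification is the corresponding space $N^cH^k(X,\CC)$. We call a complex cohomology class \emph{algebraic} if it is a complex linear combination of classes of subvarieties.

\begin{rem}\label{functorial}
The filtration $N^\bullet$ is compatible with pullbacks, products and, up to the usual shift, pushforwards \cite{ak}. Thus coniveaux add under exterior products, and an algebraic correspondence of bidegree $(e,e)$, with $e\in\mathbb{Z}$, maps $N^c$ into $N^{c+e}$.
\end{rem}

\begin{rem}\label{gysin}
By \cite[Corollaire 8.2.8]{hodge3}, $N^1H^k(X,\Q)$ is the image of a Gysin map from $H^{k-2}(X',\Q)(-1)$, where $X'$ is a resolution of a divisor in $X$. In particular, it has no part of type $(k,0)$.
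\end{rem}

\subsection{Hodge Classes and Algebraic Classes}

Let $X$ be a smooth projective curve and let $V=H^1(X,\Q)$. We regard $V^{\otimes k}$ as a summand of $H^k(X^k,\Q)$. The \emph{Hodge group} $Hg(V)$ is the subgroup of $GL(V)$ fixing all Hodge classes in the spaces $V^{\otimes k}$. It is connected and reductive, and its rational subrepresentations in $V^{\otimes k}$ are the sub-Hodge structures.

\begin{rem}\label{motivic}
Let $Alg(V)\supseteq Hg(V)$ be the subgroup fixing all algebraic classes in the spaces $V^{\otimes k}$. Homological and numerical equivalence agree on powers of $X$, so the motives generated by $X$ form a semisimple Tannakian category. Hence every tensor fixed by $Alg(V)$ is algebraic \cite[Chapter 6]{andre}.
\end{rem}

\subsection{The Middle Exterior Power}\label{middle}

Let $W=W^{1,0}\oplus W^{0,1}$ be a complex orthogonal space of dimension $2m$, written as a sum of two isotropic subspaces. Under $SO(W)$, the space $\ext^mW$ is the sum of two irreducible representations, with highest weights $(1,\dots,1,\pm1)$. We denote by $\ext^m_+W$ the one containing $\ext^mW^{1,0}$ and by $\ext^m_-W$ the other. Each occurs exactly once in $W^{\otimes m}$. Indeed, a highest weight vector of either weight lies in $I^{\otimes m}$ for the corresponding maximal isotropic subspace $I$, and is invariant under $SL(I)$.

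\section{Representations Attached to an \'Etale Cover}\label{covers}

Let a finite group $G$ act freely on a connected smooth projective curve $X$, and suppose that $X/G$ has genus $g\ge4$. Put $V=H^1(X,\Q)$. For a complex representation $\rho$ of $G$ let
\[
W_\rho=(V_\CC\otimes\rho)^G .
\]
This is the first cohomology group of the local system on $X/G$ defined by $\rho$. We have $V_\CC=\bigoplus_\rho W_\rho\otimes\rho^*$, summed over the irreducible $\rho$. For irreducible $\rho$, Riemann--Roch shows that $W^{1,0}_\rho$ and $W_\rho^{0,1}$ have the same dimension $d_\rho$, which is $(g-1)\dim\rho$ if $\rho$ is nontrivial.

Let $\bL$ be the centralizer of $G$ in $Sp(V_\CC)$, and let $\bH\subset\bL$ be the subgroup acting with determinant one on every $W_\rho$. These groups have one factor for each pair $\{\rho,\rho^*\}$ of irreducible representations. Table \ref{basic} lists the factors, together with certain irreducible representations that we call \emph{basic}. In its last row both $\rho$ and $\rho^*$ contribute.

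\begin{table}[h]
\caption{The Factors of $\bL$ and $\bH$}\label{basic}
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|c|}
\hline
$\rho$ & Albert Type & $\bL$ & $\bH$ & Basic Representations\\
\hline\hline
orthogonal & I or II & $Sp(W_\rho)$ & $Sp(W_\rho)$ & $\ext^j_{\mathrm{prim}}W_\rho$ for $j\le d_\rho$\\
\hline
symplectic & III & $O(W_\rho)$ & $SO(W_\rho)$ & $\ext^jW_\rho$ for $j<d_\rho$, and $\ext_\pm^{d_\rho}W_\rho$\\
\hline
not self-dual & IV & $GL(W_\rho)$ & $SL(W_\rho)$ & $\ext^jW_\rho$ for $j\le d_\rho$\\
\hline
\end{tabular}
\end{table}

\begin{rem}\label{weights}
The cocharacter acting by $z$ on $V^{1,0}$ and by $z^{-1}$ on $V^{0,1}$ takes values in $\bH$. Choose a maximal torus and a Borel subgroup for which it is dominant. The highest weights of the basic representations generate the monoid of dominant weights of $\bH$. The highest weight vector of $\ext^{d_\rho}_-W_\rho$ has Hodge type $(d_\rho-1,1)$. That of any other basic representation in $\ext^jW_\rho$ has type $(j,0)$.
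\end{rem}

\begin{defn}\label{monomial}
The group $G$ is \emph{symplectically monomial} if every irreducible symplectic representation of $G$ has the form $\Ind_{G_2}^G\chi$, where $G_2$ has index two in a subgroup $G_1\subseteq G$, and $\chi$ is a one-dimensional character such that $\Ind_{G_2}^{G_1}\chi$ has trivial determinant.
\end{defn}

The condition is empty for groups with no irreducible symplectic representation, such as symmetric groups and groups of odd order.

\begin{lem}\label{supersolvable}
Supersolvable groups are symplectically monomial.
\end{lem}

\begin{proof}
A finite supersolvable subgroup of a compact Lie group normalizes a maximal torus \cite[Th\'eor\`eme 1]{bs}. Apply this to the image of $G$ in a compact symplectic group under an irreducible representation. Then $G$ permutes the weight lines of the torus, and it does so transitively. Let $\ell,\ell'$ be two lines of opposite weight. Take for $G_2$ the stabilizer of $\ell$, acting on it by $\chi$, and for $G_1$ the stabilizer of $\{\ell,\ell'\}$. The group $G_1$ preserves the symplectic form on $\ell\oplus\ell'$.
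\end{proof}

\section{Theta Divisors on Twisted Prym Varieties}\label{theta}

In Sections \ref{theta}--\ref{coniveauiii}, $\pi\colon\tC\to C$ is a connected \'etale double cover, with involution $\iota$, defined by a line bundle $\eta$ of order two. The genus of $C$ is $n+1\ge4$ and $m=2n$, so that $\tC$ has genus $m+1$. We write line bundles additively and put
\[
a(x)=\mathcal{O}(x-\iota x),\qquad\text{so that }a(\iota x)=-a(x).
\]
Let $\Theta\subset\Pic^m(\tC)$ be the divisor of effective line bundles. We recall some facts from \cite{mumford}. The kernel of the norm map has two components. Its identity component is the Prym variety $P$, which has dimension $n$ and is generated by the differences $a(x)-a(y)$. The points $a(x)$ lie in the other component. The two components $P^+$ and $P^-$ of $\Nm^{-1}(K_C)$ consist of the bundles with $h^0$ even and odd, respectively, and $\Theta|_{P^+}=2\Xi$ for a divisor $\Xi$.

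We shall work with
\[
Y=\Nm^{-1}(K_C+\eta)=Y_0\sqcup Y_1,\qquad Z=Y\cap\Theta=Z_0\sqcup Z_1 .
\]
Each $Y_i$ is a translate of $P$, and adding $a(x)$ exchanges them. Let $Y^{\ge r}\subset Y$ be the locus where $h^0\ge r$, and let $Z^\circ=Z_0^\circ\sqcup Z_1^\circ$ be the locus where $h^0=1$. The variety
\[
\widetilde Z=\{D\in\Sym^m\tC\mid \pi_*D\in|K_C+\eta|\}
\]
is finite and flat over $|K_C+\eta|=\mathbb{P}^{n-1}$ and maps onto $Z$. Since $\Theta$ is ample, each $Z_i$ is therefore a nonempty divisor in $Y_i$.

\subsection{Translation by $a(x)$}

\begin{lem}\label{step}
Let $L$ lie in $Y$ or in $\Nm^{-1}(K_C)$, and let $r=h^0(L)$.
\begin{enumerate}
\item For all $x$ we have $|h^0(L+a(x))-r|\le1$. If $r>0$, then $h^0(L+a(x))=r-1$ for all but finitely many $x$.
\item If $r=1$ and $L=\mathcal{O}(D)$ with $D$ effective, then the pullback of $\Theta$ under $x\mapsto L+a(x)$ is $2\,\iota D$.
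\end{enumerate}
\end{lem}

\begin{proof}
The inequality is clear. Since $K_{\tC}-L=\iota^*L$, Riemann--Roch gives $h^0(L+x)=h^0(L-\iota x)+1$. If $r>0$ and $\iota x$ is not a base point of $L$, then $H^0(L+x)=H^0(L)$, and so $h^0(L+x-\iota x)=r-1$. This proves (1).

For (2), pull back $\Theta$ under $(x,y)\mapsto L+x-y$. By Riemann's theorem, the restriction to a general curve $\{x\}\times\tC$ is $D+x$. By Serre duality, the restriction to a general curve $\tC\times\{y\}$ is $\iota D+y$. The pullback is thus the sum of the diagonal, $\tC\times D$ and $\iota D\times\tC$. Now restrict to $y=\iota x$.
\end{proof}

\begin{lem}\label{smooth}
Let $L=\mathcal{O}(D)\in Z^\circ$. The divisor $Z$ is reduced and smooth at $L$, and its Gauss map sends $L$ to $\pi_*D\in|K_C+\eta|$. The pullback of $Z$ under $(x,y)\mapsto L+a(x)+a(y)$ is a divisor in $\tC^2$, containing the curve $y=\iota x$ with multiplicity one.
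\end{lem}

\begin{proof}
By Riemann's singularity theorem, $\Theta$ is smooth at $L$, and its conormal direction is the one-form $\omega$ with divisor $D+\iota D$. This form is anti-invariant because $\pi_*D\in|K_C+\eta|$. The anti-invariant forms make up the cotangent space of $Y$, so $\omega$ is nonzero on $Y$. Finally, $a^*\omega=2\omega$. Hence a local equation of $Z$, evaluated at $L+a(x)+a(y)$, has nonzero derivative in $y$ at a general point $(x,\iota x)$.
\end{proof}

For $L\in Y$ and $x_1,x_2,\ldots\in\tC$, write $L_j=L+a(x_1)+\dots+a(x_j)$. The following closed subset will be the support that we are looking for:
\begin{equation}\label{defD}
\mathcal{D}=\{(x_1,\dots,x_m)\in\tC^m\mid L_0,L_2,L_4,\dots,L_m\in Z\text{ for some }L\in Y\}.
\end{equation}

\begin{prop}\label{proper}
We have $\mathcal{D}\ne\tC^m$.
\end{prop}

\begin{proof}
Stratify the set of tuples $(x_1,\dots,x_m,L)$ occurring in \eqref{defD} by the numbers $r_j=h^0(L_j)$. We show that each stratum has dimension less than $m$. The involution taking a tuple to $(\iota x_m,\dots,\iota x_1,L_m)$ reverses the sequence $(r_j)$, so we may assume $r_m\ge r_0$.

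Let $j<m$ be even and fix $L_j$. We claim that $(x_{j+1},x_{j+2})$ varies in a set of dimension at most $1+(r_j-r_{j+2})/2$. If $r_{j+1}=0$, then $r_j=r_{j+2}=1$, and the claim follows from Lemma \ref{smooth}. Otherwise, let $d$ be the number of steps, among these two, at which $h^0$ decreases. By Lemma \ref{step}(1), the dimension is at most $d$, and $r_{j+2}\le r_j-d+(2-d)$. This proves the claim.

Since $L$ varies in $Z$, the stratum has dimension at most $(n-1)+n+(r_0-r_m)/2<m$.
\end{proof}

\subsection{Very General Curves}

\begin{lem}\label{general}
If $C$ is very general, then $Z_0$ and $Z_1$ are irreducible, and $\dim Y^{\ge r}\le n-1-r$ for $r\ge2$. (A set of negative dimension is empty.)
\end{lem}

\begin{proof}
The system $|K_C+\eta|$ has no base point, since a base point would give $\eta=\mathcal{O}(p-p')$ and make $C$ hyperelliptic. We claim that the map to $\mathbb{P}^{n-1}$ is birational onto its image. Otherwise the image is rational, because the Jacobian of $C$ is simple. As the system is complete, the image then has degree $n-1$, which must divide $2n$. This forces $n=3$ and $\eta=2\Lambda-K_C$ for a pencil $\Lambda$ of degree three. But $2\Lambda-K_C$ specializes to zero on a genus four curve lying on a quadric cone, whereas a point of order two cannot specialize to zero. This proves the claim.

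Consider the monodromy of the $2m$ points of $\tC$ above a general divisor of $|K_C+\eta|$. It is transitive on ordered pairs $(x,y)$ with $\pi(x)\ne\pi(y)$, because the corresponding incidence variety is birational to a $\mathbb{P}^{n-3}$-bundle over $\tC^2$. A simply tangent hyperplane contributes a permutation $(x\;y)(\iota x\;\iota y)$, as in \cite[Chapter III, \S1]{acgh}. Hence all permutations of this form occur, and so do their products $(x\;\iota x)(y\;\iota y)$. There are therefore at most two orbits on a general fiber of $\widetilde Z\to\mathbb{P}^{n-1}$.

It follows that $\widetilde Z$ has exactly two irreducible components, which map generically finitely onto $Z_0$ and $Z_1$. The fiber over $L$ is $|L|$. So for $r\ge2$ the preimage of $Y^{\ge r}$ has dimension at most $n-2$, with fibers of dimension at least $r-1$.
\end{proof}

\section{Local Systems Attached to the Theta Divisor}\label{local}

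From now on, $\cM$ is a rank one local system of finite order on $\tC$, with a trivialization of $\det\pi_*\cM$. The trivialization gives flat pairings
\[
\beta\colon\cM_x\otimes\cM_{\iota x}\to\CC,\qquad \beta(u,v)=-\beta(v,u).
\]
The associated line bundle $[\cM]\in\Pic^0(\tC)$ has norm $\eta$. In particular $\cM$ is nontrivial, and its only cohomology is
\[
W=H^1(\tC,\cM),
\]
of dimension $2m$. The form $Q(w,w')=\int_{\tC}\beta(w\cup\iota^*w')$ is symmetric and nondegenerate.

In this section and the next we assume that $C$ is very general. Put $U=Y_0\setminus Z_0$.

\begin{prop}\label{systems}
For a suitable numbering of the components of $Y$, there are rank one local systems of finite order $\cT_0$ on $U$ and $\cT_1$ on $Z_1^\circ$ such that $\cT_0$ has monodromy $-1$ around $Z_0$, and there is a flat isomorphism
\[
\phi\colon\cM_x\otimes(\cT_1)_z\longrightarrow(\cT_0)_{z+a(x)}
\]
over the set of $(x,z)\in\tC\times Z_1^\circ$ with $z+a(x)\in U$.
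\end{prop}

\begin{proof}
For $i=0,1$, choose a square root $\mathcal{N}_i$ of $\mathcal{O}(Z_i)$ on $Y_i$. It is algebraically equivalent to a translate of $\mathcal{O}(\Xi)$. Let $\mathcal{E}_i$ be the sign local system on $Y_i\setminus Z_i$ of the associated double cover. By Lemma \ref{step}(2), the pullback of $Z_i$ to the smooth connected variety $\tC\times Z^\circ_{1-i}$ has even multiplicities. So the pullback of $\mathcal{E}_i$ extends to this whole product, and has the form $\cM_i\boxtimes\mathcal{E}'_i$. If $z=\mathcal{O}(D)\in Z_{1-i}^\circ$ and $a_z(x)=z+a(x)$, then
\[
[\cM_i]=a_z^*\mathcal{N}_i-\iota D=a_z^*\mathcal{N}_i-K_{\tC}+z .
\]

The map $a_z^*\colon\Pic^0(Y_i)\to\Pic^0(\tC)$ is dual to $1-\iota^*\colon\Pic^0(\tC)\to P$, so it is an isogeny onto $P$. Hence the coset $a_z^*\mathcal{N}_i+P$ is independent of $i$ and $z$, and can be computed from $\Xi\subset P^+$ and any point of $P^-$. A general point $\mathcal{O}(D')$ of $P^-$ has $h^0=1$, since the effective divisors with norm in $|K_C|$ form a family of dimension $n$. For such a point, Lemma \ref{step}(2) shows that $\Xi$ pulls back to $\iota D'$. The coset therefore has norm $K_C$.

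It follows that $[\cM_0]$ and $[\cM_1]$ lie in the two different components of $\Nm^{-1}(\eta)$. Number the components so that $[\cM]-[\cM_0]\in P$. Then $\cM\cong\cM_0\otimes a_z^*\mathcal{A}$ for a local system $\mathcal{A}$ of finite order on $Y_0$. Take $\cT_0=\mathcal{E}_0\otimes\mathcal{A}$. Its pullback extends to a local system of the form $\cM\boxtimes\cT_1$.
\end{proof}

For $u\in\cM_x$ write $\phi_u=\phi(u\otimes-)$. If $L\in U$ and $L+a(x)\in Z_1$, then $L+a(x)\in Z_1^\circ$ by Lemma \ref{step}(1). We can then define $\psi_u\colon(\cT_0)_L\to(\cT_1)_{L+a(x)}$ by
\begin{equation}\label{inverse}
\phi_{u'}\psi_u=\beta(u,u'),\qquad\text{or equivalently}\qquad\psi_u\phi_{u'}=\beta(u,u'),\qquad\text{for all }u'\in\cM_{\iota x}.
\end{equation}

We need to know how these maps commute. In $\tC^2\times U$, with coordinates $(x,y,L)$, consider the smooth divisors
\[
\Delta_1=\{L+a(x)\in Z_1\},\qquad\Delta_2=\{L+a(y)\in Z_1\},\qquad\Gamma=\{y=\iota x\},
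\]
and the open set $O=\{L+a(x)+a(y)\in U\}$. Let $\cH$ be the local system on $O$ with stalks
\[
\Hom\bigl(\cM_x\otimes\cM_y\otimes(\cT_0)_L,\ (\cT_0)_{L+a(x)+a(y)}\bigr).
\]
It has flat sections $\sigma_1(u,v)=\phi_v\psi_u$ along $\Delta_1\cap O$, $\sigma_2(u,v)=\phi_u\psi_v$ along $\Delta_2\cap O$, and $\beta(u,v)$ along $\Gamma$. A divisor $\Delta$ with a flat section $\sigma$ has a cycle class $[\Delta,\sigma]\in H^2(O,\cH)$.

\begin{prop}\label{sign}
The following hold.
\begin{enumerate}
\item $\sigma_1=-\sigma_2$ at every point of $\Delta_1\cap\Delta_2\cap O$ with $x\ne y$.
\item $[\Delta_1,\sigma_1]-[\Delta_2,\sigma_2]=-2[\Gamma,\beta]$ in $H^2(O,\cH)$.
\end{enumerate}
\end{prop}

\begin{proof}
We first describe $\cH$ by means of the Szeg\H{o} kernel. The determinant below is the one in Fay's trisecant identity \cite{fay}.

For $L\in U$, the bundles $L$ and $L'=\iota^*L=K_{\tC}-L$ have no cohomology. So $L\boxtimes L'$ has a nonzero section $s_L$ with a simple pole along the diagonal, unique up to scalar, and its residue is a nonzero constant. Put $k(x,y)=s_L(\iota x,y)$. This spans the sections of $(L'\boxtimes L')(\Gamma)$, and locally on $U$ it can be chosen to vary algebraically with $L$. Its zero divisor $E\subset\tC^2\times U$ is disjoint from $\Gamma$, and is symmetric in $x$ and $y$ by uniqueness.

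The section $s_L(-,x)$ spans $H^0(L+x)$, so $\Delta_1$ is the divisor of $k(x,x)$. Likewise $\Delta_2$ is that of $k(y,y)$. For $y\ne x,\iota x$, the sections $s_L(-,x)$ and $s_L(-,y)$ form a basis of $H^0(L+x+y)$. Evaluating them at $\iota x$ and $\iota y$ gives a two-term complex that computes the cohomology of $L+a(x)+a(y)$. Let $B$ be the pullback of $Z_0$ under $(x,y,L)\mapsto L+a(x)+a(y)$. Away from $\Gamma$ and the diagonal $x=y$, it is thus the divisor of
\begin{equation}\label{fayeq}
k(x,x)k(y,y)-k(x,y)k(y,x).
\end{equation}
Consider the rational function
\[
R=\frac{k(x,x)k(y,y)}{k(x,y)k(y,x)},\qquad\operatorname{div}R=\Delta_1+\Delta_2+2\Gamma-2E .
\]
The divisors $\operatorname{div}(1-R)$ and $B$ agree modulo two. Away from $\Gamma$ and the diagonal this follows from \eqref{fayeq}. Neither contains $\Gamma$. Both have even multiplicity along the diagonal, since both are pulled back from $\Sym^2\tC\times U$. So $t^2=1-R$ defines, after normalization, an \'etale double cover $\widetilde O\to O$. If $\mathcal{K}$ is its sign local system, then $\cH\otimes\mathcal{K}^{-1}$ extends to a local system on $\tC^2\times U$.

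The set $(\Delta_1\cup\Delta_2\cup\Gamma)\setminus E$ misses the diagonal and, by \eqref{fayeq}, lies in $O$. On it we have $R=0$, so the lift $t=1$ gives a flat section $\kappa$ of $\mathcal{K}$. The divisor $\Delta_1$ is a union of curves $\{x\}\times\tC\times\{L\}$. Each of these meets $\Gamma$, and hence is not contained in $E$. The same holds for $\Delta_2$ and the curves $\tC\times\{y\}\times\{L\}$. Both $\cH$ and $\mathcal{K}$ are trivial on $\Gamma$ and on dense open subsets of these curves. The first homology of $\tC^2\times U$ is generated by that of $\Gamma$ and of one curve of each kind. Therefore $\cH\cong\mathcal{K}$.

Normalize this isomorphism so that $\beta=\kappa$ on the connected set $\Gamma$. By \eqref{inverse} and the antisymmetry of $\beta$, we have $\sigma_1=\beta$ on $\Delta_1\cap\Gamma$ and $\sigma_2=-\beta$ on $\Delta_2\cap\Gamma$. Continuing along the curves above gives
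\[
\sigma_1=\kappa\ \text{ on }\Delta_1\setminus E,\qquad\sigma_2=-\kappa\ \text{ on }\Delta_2\setminus E .
\]
A point as in (1) either lies on $\Gamma$ or is a point where \eqref{fayeq} is nonzero. In both cases it is not on $E$, which proves (1).

Since $(1-t)(1+t)=R$, the function $(1-t)/(1+t)$ on $\widetilde O$ has divisor $F^+-F^-$, where $F^\pm$ is the lift of $\Delta_1+\Delta_2+2\Gamma$ on which $t=\pm1$. The class of this principal divisor is zero. In the anti-invariant part $H^2(O,\mathcal{K})$ of $H^2(\widetilde O,\CC)$, this reads $[\Delta_1,\kappa]+[\Delta_2,\kappa]+2[\Gamma,\kappa]=0$, which is (2).
\end{proof}

\begin{cor}\label{commute}
Suppose that $z$ and $z+a(x)+a(y)$ lie in $Z_1$, and that $z+a(x)$ and $z+a(y)$ lie in $U$. For $u\in\cM_x$ and $v\in\cM_y$, we have on $(\cT_1)_z$
\[
\psi_v\phi_u-\psi_u\phi_v=\begin{cases}0&\text{if }y\ne\iota x,\\-2\beta(u,v)&\text{if }y=\iota x.\end{cases}
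\]
\end{cor}

\begin{proof}
The second case is \eqref{inverse}. In the first, take $u\ne0$ and a nonzero $u'\in\cM_{\iota x}$. Proposition \ref{sign}(1) at the point $(\iota x,y,z+a(x))$ gives $\phi_v\psi_{u'}=-\phi_{u'}\psi_v$. Compose with $\psi_u$ on the left and $\phi_u$ on the right. By \eqref{inverse}, we obtain $\beta(u',u)\psi_u\phi_v=-\beta(u,u')\psi_v\phi_u$, and $\beta$ is antisymmetric.
\end{proof}

\section{Clifford Multiplication}\label{clifford}

Let $\cS_0$ and $\cS_1$ be the simple perverse sheaves on $Y$ obtained by intermediate extension of $\cT_0[n]$ and $\cT_1[n-1]$. They are of geometric origin, since the local systems have finite order. The stalks of $\cS_0$ vanish along $Z_0^\circ$, because the local monodromy there is $-1$. The sheaf $\cS_1$ is supported on $Z_1$.

\subsection{Convolution}

Let $f_k\colon\tC^k\times Y\to Y$ send $(x_1,\dots,x_k,L)$ to $L_k$. This map is smooth and projective, with fiber $\tC^k$. For a constructible complex $\cF$ on $Y$ put
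\[
\Phi\cF=Rf_{1*}(\cM[1]\boxtimes\cF),\qquad\text{so that}\qquad\Phi^k\cF=Rf_{k*}(\cM^{\boxtimes k}[k]\boxtimes\cF).
\]
The K\"unneth formula gives
\begin{equation}\label{kunneth}
H^d(Y,\Phi^k\cF)=W^{\otimes k}\otimes H^d(Y,\cF).
\end{equation}
By adjunction, a morphism $\Phi^k\cF\to\cG$ is the same as a morphism
\[
\cM^{\boxtimes k}[k]\boxtimes\cF\longrightarrow f_k^!\cG=f_k^*\cG[2k]
\]
on $\tC^k\times Y$, which we call its \emph{local form}. The local form of a composite $\Phi^{k+1}\cF\to\Phi\cG\to\cG'$ is the composite of the two local forms, pulled back to $\tC^{k+1}\times Y$. We fix once and for all the identifications that move shifts past tensor products. Another choice would only change an overall sign in Proposition \ref{relation}.

\begin{lem}\label{exact}
If $\cF$ is a semisimple perverse sheaf of geometric origin, then so is $\Phi\cF$.
\end{lem}

\begin{proof}
We may assume that $\cF$ is simple. The complex $\Phi\cF$ lies in perverse degrees $-1,0,1$. By the decomposition theorem and the relative hard Lefschetz theorem \cite[6.2.5, 6.2.10]{bbd}, it suffices to show that $\cG={}^p\!H^{-1}(\Phi\cF)$ is zero. By \cite[4.2.6]{bbd}, $f_1^*\cG[1]$ is a subobject of the simple object $\cM[1]\boxtimes\cF$. So if $\cG\ne0$, then $f_1^*\cG\cong\cM\boxtimes\cF$.

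Restricting to $\{x\}\times Y$, we see that $\cG$ is the translate of $\cF$ by $a(x)$ for every $x$. Thus $\cG$ is isomorphic to all its translates by $P$, and its cohomology sheaves are local systems. A nonzero one has a subsystem of rank one, as $\pi_1(P)$ is abelian. Restricting to a curve $\tC\times\{L\}$ shows that this subsystem pulls back to $\cM$. Then $[\cM]\in P$, contradicting $\Nm[\cM]=\eta$.
\end{proof}

\begin{lem}\label{maps}
There are morphisms $\gamma\colon\Phi\cS_1\to\cS_0$ and $\gamma\colon\Phi\cS_0\to\cS_1$ with the following local forms.
\begin{enumerate}
\item On $f_1^{-1}(U)$, the first is the Gysin map of the smooth divisor $\{L\in Z_1\}$, with coefficient $\phi$.
\item On $\tC\times U$, the second is restriction to the smooth divisor $\{L+a(x)\in Z_1\}$, followed by $\psi$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Phi\cS_1$ is a semisimple perverse sheaf, any morphism over $U$ between it and $\cS_0$, in either direction, extends uniquely to $Y$. This gives (1).

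For (2), let $p\colon\tC\times Y\to Y$ be the projection. A morphism $\cM[1]\boxtimes\cS_0\to f_1^*\cS_1[2]$ is the same as a morphism $\cS_0\to Rp_*(\cM^{-1}[1]\otimes f_1^*\cS_1)$. The involution $(x,L)\mapsto(\iota x,L+a(x))$ exchanges $p$ and $f_1$, and $\iota^*\cM^{-1}\cong\cM$. So the target is isomorphic to $\Phi\cS_1$, and the morphism prescribed over $U$ again extends.
\end{proof}

\subsection{The Clifford Relation}

Write $\gamma^k$ for the morphism from $\Phi^k\cS_i$ obtained by applying $\gamma$ $k$ times. Let $\tau$ be the involution of $\Phi^2\cS_i$ induced by exchanging the factors of $\tC^2$ and of $\cM\boxtimes\cM$. Let $\varepsilon\colon\Phi^2\cS_i\to\cS_i$ be given by restricting to $y=\iota x$, applying $\beta$, and integrating over $\tC$.

\begin{prop}\label{relation}
For $i=0,1$ we have $\gamma^2-\gamma^2\tau=-2\varepsilon$ as morphisms $\Phi^2\cS_i\to\cS_i$.
\end{prop}

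\begin{proof}
By Lemma \ref{exact}, these are morphisms from a perverse sheaf to a simple perverse sheaf. It therefore suffices to compare their local forms on $f_2^{-1}(Y')$, for some Zariski-open $Y'\subset Y_i$ meeting the support of $\cS_i$. We take for $Y'$ the complement in $Y_i$ of the closed sets
\[
Y^{\ge2}+a(\tC)\qquad\text{and}\qquad Y^{\ge2}+a(\tC)+a(\tC)\supseteq Y^{\ge2}.
\]
By Lemma \ref{general}, they have dimension at most $n-2$ and $n-1$, so $Y'$ is nonempty. For $i=1$ we must also check that the second set does not contain $Z_1$. Let $F$ be an irreducible component of $Y^{\ge2}$. If $F\subset Y^{\ge3}$, then $F+a(\tC)+a(\tC)$ has dimension at most $n-2$. Otherwise it is irreducible of dimension at most $n-1$, and its general point has $h^0=0$ by Lemma \ref{step}(1). In neither case does it contain $Z_1$.

\emph{The case $i=0$.} On $f_2^{-1}(Y')$ we have $h^0(L)\le1$. Since $\cS_0$ vanishes along $Z_0^\circ$, the source of the local forms is extended by zero from the open set $O$ of Section \ref{local}. So it suffices to compare them on $O$, where they are elements of $H^2(O,\cH)$. By Lemma \ref{maps}, the local form of $\gamma^2$ is restriction to $\Delta_1$ followed by the Gysin map, with coefficient $\phi_v\psi_u$. This is $[\Delta_1,\sigma_1]$. The local forms of $\gamma^2\tau$ and $\varepsilon$ are $[\Delta_2,\sigma_2]$ and $[\Gamma,\beta]$. The relation is now Proposition \ref{sign}(2).

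\emph{The case $i=1$.} Put $Z'=Z_1\cap Y'$. The target of the local forms is a local system, shifted by $n+3$, on the smooth variety $T=f_2^{-1}(Z')\cong\tC^2\times Z'$. So the morphisms are determined by their restrictions to $T$. On $T$ we have $h^0(L)\le1$, and the source restricts to a local system, shifted by $n+1$, on
\[
\Delta=T\cap\{L\in Z_1\}.
\]
By Lemma \ref{smooth}, $\Delta$ is a divisor in $T$, containing $\{y=\iota x\}$ with multiplicity one. Since $T$ is smooth, each of the three morphisms is an element of the top Borel--Moore homology of $\Delta$, with coefficients in a local system. Such an element is determined by its restriction to any dense Zariski-open subset.

We use the subset where $L+a(x)$ and $L+a(y)$ both lie in $U$. To see that it is dense, fix $z'=L+a(x)+a(y)\in Z'$. By Lemma \ref{step}(1), the point $L+a(x)=z'+a(\iota y)$ lies in $Z_0$ for only finitely many $y$. For each of these it has $h^0=1$, by the choice of $Y'$, and then $L\in Z_1$ for only finitely many $x$. The same holds with $x$ and $y$ exchanged. So the complement of our subset has dimension at most $n-1$, while $\Delta$ has pure dimension $n$.

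Where $L+a(x)\in U$, the local form of $\gamma^2$ is the Gysin map of $\{L\in Z_1\}$ followed by restriction to $T$. It is therefore the class of the divisor $\Delta$, counted with its multiplicities, with coefficient $\psi_v\phi_u$. Similarly, $\gamma^2\tau$ is the class of the same divisor with coefficient $\psi_u\phi_v$. By Corollary \ref{commute}, the difference is the class of $\{y=\iota x\}$ with coefficient $-2\beta$, which is the local form of $-2\varepsilon$.
\end{proof}

\begin{cor}\label{module}
There is an integer $d$ such that the spaces $S_i=H^d(Y,\cS_i)$ are both nonzero. The maps $\gamma(w)\colon S_i\to S_{1-i}$, for $w\in W$, make $S_0\oplus S_1$ a graded module over the Clifford algebra of $(W,\pm Q)$.
\end{cor}

\begin{proof}
Under \eqref{kunneth}, $\tau$ sends $w\otimes w'$ to $-w'\otimes w$, and $\varepsilon$ is contraction with $\pm Q$. So Proposition \ref{relation} gives
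\[
\gamma(w)\gamma(w')+\gamma(w')\gamma(w)=\pm2Q(w,w')
\]
in every degree $d$. In particular $\gamma(w)$ is invertible when $Q(w,w)\ne0$, and it remains to show that $\cS_0$ has some nonzero cohomology.

The Euler characteristic of a perverse sheaf on an abelian variety is the sum of the degrees of the Gauss maps of the components of its characteristic cycle, each counted with its nonnegative multiplicity \cite{fk}. The sheaf $\cS_0$ has generic rank one and vanishes along $Z_0^\circ$, so the conormal variety of $Z_0$ has multiplicity one. Its Gauss map is dominant by Lemma \ref{smooth}. Hence $\chi(Y,\cS_0)>0$.
\end{proof}

\section{Coniveau for Type III Factors}\label{coniveauiii}

We now drop the assumption that $C$ is very general.

\begin{thm}\label{support}
Let $\pi\colon\tC\to C$ be any connected \'etale double cover of a curve of genus $n+1\ge4$, and let $m=2n$. Let $\cM$ be a rank one local system of finite order on $\tC$ with $\det\pi_*\cM$ trivial, and let $W=H^1(\tC,\cM)$. Then
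\[
\ext^m_-W\subset W^{\otimes m}=H^m(\tC^m,\cM^{\boxtimes m})
\]
restricts to zero on the complement of the proper closed subset $\mathcal{D}$ defined in \eqref{defD}.
\end{thm}

\begin{proof}
Let $\Omega=\tC^m\setminus\mathcal{D}$, which is dense by Proposition \ref{proper}. The hypothesis on $\cM$ is preserved by inversion. We may therefore prove the statement for $W^*=H^1(\tC,\cM^{-1})$, whose orthogonal form is dual to $Q$ up to a scalar.

Suppose first that $C$ is very general. The local form of $\gamma^m\colon\Phi^m\cS_1\to\cS_1$ is a composite
\[
\cF_0\longrightarrow\cF_1\longrightarrow\cdots\longrightarrow\cF_m
\]
on $\tC^m\times Y$, in which $\cF_j$ is supported on $\{L_j\in Z_1\}$ for every even $j$. A morphism to a complex supported on a closed set factors through the restriction of its source to that set. By induction, the composite factors through the restriction of $\cF_0$ to the intersection of all these supports. Over $\Omega$ the intersection is empty, so the local form vanishes on $\Omega\times Y$. Taking cohomology with compact supports, we find that the image of $H^m_c(\Omega,\cM^{\boxtimes m})$ in $W^{\otimes m}$ is killed by
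\[
W^{\otimes m}\longrightarrow\End(S_1),\qquad w_1\otimes\dots\otimes w_m\longmapsto\gamma(w_m)\cdots\gamma(w_1).
\]

By Corollary \ref{module}, $S_1$ is a nonzero module over the even Clifford algebra, so it contains a half-spin module $S$. The image of $H^m_c$ thus lies in the kernel of the $SO(W)$-equivariant multiplication map $\mu\colon W^{\otimes m}\to\End(S)$. This map is nonzero on $\ext^mW$. Indeed, $\ext^mW$ embeds in the even Clifford algebra, and a reflection preserves it while exchanging the two simple factors of that algebra. So one of the representations $\ext^m_\pm W$ is not contained in $\ker\mu$. As it has multiplicity one in $W^{\otimes m}$ (Section \ref{middle}), the dual summand of $\ext^mW^*$ annihilates $\ker\mu$. By Poincar\'e duality, that summand restricts to zero on $\Omega$. It cannot be $\ext^m_+W^*$, which contains a nonzero class of type $(m,0)$: this would contradict Remark \ref{gysin} on a finite \'etale cover trivializing the local system. This proves the theorem for very general $C$.

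For an arbitrary $C$, deform $(C,\pi,\cM)$ over a small ball in which very general curves are dense, and trivialize the family differentiably. The subspace $\ext^m_-W^*$ is then constant. The union of the sets $\mathcal{D}$ is closed, since the family of varieties $Y$ is proper. Hence a compact cycle in $\Omega$ stays in $\Omega$ for all nearby curves, and so it pairs to zero with $\ext^m_-W^*$. As this holds for every cycle, the restriction to $\Omega$ is zero.
\end{proof}

\section{Hodge Classes and Hodge Groups of \'Etale Covers}\label{hodgegroups}

We return to the notation of Section \ref{covers}. The two propositions below hold for every finite group $G$. Their proofs use known methods, and we include them for completeness.

\begin{prop}\label{algebraic}
Every $\bH$-invariant tensor in $V_\CC^{\otimes k}$ is algebraic, and $Hg(V)_\CC\subseteq\bH$.
\end{prop}

\begin{proof}
By Remark \ref{motivic}, it suffices to show that $Alg(V)_\CC\subseteq\bH$. This group fixes the classes of the graphs of the elements of $G$, so it lies in $\bL$. We must show that it acts trivially on each $\det W_\rho$. The character by which it acts is multiplicative for direct sums of representations. By Brauer's induction theorem, we may thus assume $\rho=\Ind_{G'}^G\chi$ with $\chi$ one-dimensional. Then $W_\rho$ is isomorphic, as a representation of $\bL$, to the subspace $H^1(C',\mathcal{L})$ of $V_\CC$, where $C'=X/G'$ and $\mathcal{L}$ is the local system given by $\chi$. If $\chi$ is trivial, this subspace is symplectic and there is nothing to prove.

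Otherwise we use Schoen's construction \cite{schoen}. Let $h$ be the genus of $C'$ and let $d=2h-2$. The local system $\mathcal{L}^{\boxtimes d}$ descends to $\Sym^dC'$, where its cohomology in degree $d$ is $\det H^1(C',\mathcal{L})$. It is trivial on $|K_{C'}|\cong\mathbb{P}^{h-1}$, so this subvariety defines a class in that line. The normal bundle of $|K_{C'}|$ is $\Omega^1_{\mathbb{P}^{h-1}}(1)$, with top Chern number $(-1)^{h-1}$. The class therefore pairs nontrivially with the analogous class for $\mathcal{L}^{-1}$, and is nonzero. Its pullback to $X^d$ is an algebraic class spanning $\det W_\rho\subset V_\CC^{\otimes d}$.
\end{proof}

\begin{defn}
The cover $X\to X/G$ is \emph{stabilized} if it is trivial over some subsurface of $X/G$ homeomorphic to a torus with one hole.
\end{defn}

Every cover with $g>|G|$ is stabilized \cite[Proposition 6.16]{dt}. For a fixed topological cover, \emph{very general} means outside a countable union of proper closed analytic subsets of the Teichm\"uller space of $X/G$. The next argument follows ideas of \cite{looijenga,gllm}; see also \cite{lls} for covers that need not be stabilized.

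\begin{prop}\label{big}
For a very general stabilized cover, $Hg(V)_\CC=\bH$.
\end{prop}

\begin{proof}
Let $\Lambda\subset\bL$ be the image of the group of orientation-preserving diffeomorphisms of $X$ commuting with $G$. At a very general point, the Hodge classes in $V^{\otimes k}$ are the classes that remain Hodge throughout Teichm\"uller space. They form a $\Lambda$-stable space with an invariant lattice and an invariant definite form, so $\Lambda$ acts on them through a finite group. Hence $Hg(V)_\CC$ contains the identity component of the Zariski closure of $\Lambda$. By Proposition \ref{algebraic}, it suffices to show that the Lie algebra $\mathfrak{m}$ of this closure contains $\mathrm{Lie}(\bH)$.

View $X/G$ as a surface of genus $g-1$ with a tube attached, the cover being trivial over this handle. Let $X_0$ be the induced cover of the surface of genus $g-1$. Identifying $V$ with homology, we have
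\[
V_\CC=V_1\oplus V_0\oplus V_{-1},\qquad V_0=H_1(X_0,\CC),\qquad V_{\pm1}=\CC[G]\lambda_\pm,
\]
where $\lambda_+$ and $\lambda_-$ are lifts of the meridian and longitude of the handle. The Dehn twists along these two curves give a copy of $\mathfrak{sl}_2$ in $\mathfrak{m}$. It contains the element acting by $j$ on $V_j$. This element defines a grading $\mathrm{Lie}(\bL)=\bigoplus_{|j|\le2}\mathfrak{l}_j$, for which $\mathfrak{m}$ is a graded subalgebra. Moreover $\mathfrak{l}_1\cong\Hom_G(V_{-1},V_0)\cong V_0$.

Drag one foot of the tube around a loop that lifts to a closed loop $\ell$ in $X_0$. This gives an element of $\Lambda$ that fixes $V_1$, fixes $V_0$ modulo $V_1$, and sends $\lambda_-$ to $\lambda_-\pm[\ell]$ modulo $V_1$. It is unipotent, and the component of its logarithm in $\mathfrak{l}_1$ is $\pm[\ell]$. The classes $[\ell]$ span $V_0$, so $\mathfrak{l}_1\subset\mathfrak{m}$. Applying $\mathfrak{sl}_2$ gives $\mathfrak{l}_{-1}\subset\mathfrak{m}$.

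Every irreducible representation of $G$ occurs in $V_0$, because $g-1\ge2$. So in each factor of Table \ref{basic} all three graded pieces of $W_\rho$ are nonzero. In block matrices one reads off that $\mathfrak{l}_1$ is nonzero in each factor and that $[\mathfrak{l}_{\pm1},\mathfrak{l}_{\pm1}]=\mathfrak{l}_{\pm2}$. The subalgebra generated by $\mathfrak{l}_1$ and $\mathfrak{l}_{-1}$ is normalized by $\mathfrak{l}_0$ and contains every other $\mathfrak{l}_j$, so it is an ideal. It meets every simple factor of $\mathrm{Lie}(\bH)$, and thus contains them all.
\end{proof}

\section{Main Results}\label{mainresults}

The first statement requires no genericity.

\begin{thm}\label{allcovers}
Let $G$ be a symplectically monomial group acting freely on a connected smooth projective curve $X$, with $X/G$ of genus $g\ge4$. Let $M\subset V_\CC^{\otimes k}$ be an $\bH$-stable subspace all of whose Hodge types $(p,q)$ satisfy $p,q\ge c$. Then $M\subset N^cH^k(X^k,\CC)$.
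\end{thm}

\begin{proof}
Let $\rho$ be an irreducible symplectic representation, and choose $G_1$, $G_2$ and $\chi$ as in Definition \ref{monomial}. Put $C=X/G_1$ and $\tC=X/G_2$, and let $\cM$ be the local system on $\tC$ given by $\chi$. Then $C$ has genus at least four and $\det\pi_*\cM$ is trivial. Frobenius reciprocity identifies $W_\rho$ with $H^1(\tC,\cM)\subset V_\CC$, compatibly with $\bL$ and with Hodge types. The form $Q$ is $\bL$-invariant, so it is the orthogonal form of Table \ref{basic} up to a scalar. Pulling back Theorem \ref{support} to $X^{d_\rho}$ gives
\begin{equation}\label{key}
\ext^{d_\rho}_-W_\rho\subset N^1H^{d_\rho}(X^{d_\rho},\CC).
\end{equation}
For the other irreducible $\rho$, choose any $\bL$-equivariant embedding $W_\rho\subset V_\CC$. Each basic representation is now a subspace of a tensor power of $V_\CC$.

We may assume that $M$ is irreducible. By Remark \ref{weights}, its highest weight is a sum of highest weights of basic representations. The tensor product of their highest weight vectors generates a copy $M_0\subset V_\CC^{\otimes k_0}$ of $M$. Let $c_0$ be the number of factors of the form $\ext_-^{d_\rho}W_\rho$. Then the highest weight vector of $M_0$ has type $(k_0-c_0,c_0)$, and $M_0\subset N^{c_0}$ by \eqref{key} and Remark \ref{functorial}.

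Since $-1\in\bH$, we have $k=k_0+2e$ for an integer $e$. Choose an $\bH$-equivariant map $V_\CC^{\otimes k_0}\to V_\CC^{\otimes k}$ taking $M_0$ isomorphically onto $M$. By Proposition \ref{algebraic}, it is an algebraic correspondence, of bidegree $(e,e)$. Hence $M\subset N^{c_0+e}$, and $M$ contains a nonzero vector of type $(k-c_0-e,c_0+e)$. The hypothesis gives $c\le c_0+e$, so $M\subset N^c$.
\end{proof}

\begin{thm}\label{main}
Let $G$ be a finite supersolvable group, or more generally a symplectically monomial group. Let $X$ be a connected \'etale Galois cover, with group $G$, of a very general curve of genus $g\ge4$. Suppose that the cover is stabilized, which is automatic if $g>|G|$. Then the General Hodge Conjecture holds for $X^r\times A$, for every $r\ge0$ and every abelian variety $A$ isogenous to an abelian subvariety of a power of the Jacobian $J(X)$.
\end{thm}

\begin{proof}
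By Proposition \ref{big}, the complexification of any sub-Hodge structure of $V^{\otimes j}$ is $\bH$-stable. So Lemma \ref{supersolvable} and Theorem \ref{allcovers} prove the conjecture for the sub-Hodge structures of $V^{\otimes j}\subset H^j(X^j,\Q)$.

The cohomology of $A$ is generated by $H^1(A,\Q)$, which is the image of a sum of copies of $V$ under an algebraic correspondence. Together with the K\"unneth formula, this gives a surjection
\[
\bigoplus_\alpha V^{\otimes j_\alpha}(-e_\alpha)\longrightarrow H^k(X^r\times A,\Q)
\]
induced by algebraic correspondences. Let $M$ be a sub-Hodge structure of the target whose types satisfy $p,q\ge c$. By semisimplicity, $M$ lifts isomorphically to the source. The projection of the lift to $V^{\otimes j_\alpha}$ has types with $p,q\ge c-e_\alpha$, so it lies in $N^{c-e_\alpha}$. Remark \ref{functorial} now gives $M\subset N^c$.
\end{proof}

\section{Applications to Abelian Varieties of Type III}\label{applications}

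For $l\ge2$, let
\[
G=\langle s,t\mid s^{2l}=1,\ t^2=s^l,\ tst^{-1}=s^{-1}\rangle
\]
be the dicyclic group of order $4l$. It is supersolvable, and for $l=2$ it is the quaternion group. Its faithful irreducible representations are two-dimensional, symplectic and Galois conjugate. They correspond to a simple factor $\mathbb{D}_l$ of $\Q[G]$, which is a totally definite quaternion algebra over $\Q(\cos(\pi/l))$. Given an \'etale $G$-cover $X$ of a curve of genus $g$, we call the isogeny factor $A$ of $J(X)$ belonging to $\mathbb{D}_l$ its \emph{quaternionic Prym variety}. Since $G$ has two generators, stabilized covers exist for all $g\ge4$. By a very general quaternionic Prym variety we mean one attached to a very general stabilized cover.

\begin{cor}\label{typeiii}
Let $l\ge2$ and $g\ge4$. A very general quaternionic Prym variety $A$ is simple of Type III, with endomorphism algebra $\mathbb{D}_l$ and dimension $(g-1)[\mathbb{D}_l:\Q]$. The General Hodge Conjecture holds for every power of $A$.
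\end{cor}

\begin{proof}
We have $H^1(A,\CC)=\bigoplus_\rho W_\rho\otimes\rho^*$, summed over the faithful irreducible $\rho$, and $\dim W_\rho=4g-4$. By Proposition \ref{big}, the Hodge group acts through $\prod_\rho SO(W_\rho)$, whose commutant is $\mathbb{D}_l\otimes_\Q\CC$. This gives the first assertion, and Theorem \ref{main} gives the second.
\end{proof}

For $l=2$ and $l=3$ the center of $\mathbb{D}_l$ is $\Q$, and we are in the situation of the introduction. The last assertion below is Abdulali's theorem, whose short proof we recall in this case.

\begin{cor}\label{extraordinary}
Let $m\ge6$ be even and let $A$ be a very general quaternionic Prym variety of dimension $2m$, with $l=2$ or $3$. Write $H^1(A,\CC)=W\oplus W$. The $\ext^m_-W$-isotypic part of $H^m(A,\CC)$ is the complexification of a nonzero rational sub-Hodge structure $M$, which is supported on a divisor. The Hodge structure $M(1)$ occurs in the cohomology of a smooth projective variety, but not in that of any abelian variety.
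\end{cor}

\begin{proof}
The isotypic part has no component of type $(m,0)$ or $(0,m)$, since $m$ is even. It is the image under cup product of the corresponding isotypic part of $H^1(A,\CC)^{\otimes m}$, so it lies in $N^1$ by Theorem \ref{allcovers}. An automorphism of $\CC$ acts on highest weights through a symmetry of the Dynkin diagram $D_m$. It therefore either preserves this isotypic part or takes it to that of $\ext^m_+W$. The latter is impossible, because $N^1$ is defined over $\Q$ and contains no nonzero class of type $(m,0)$. So $M$ is rational. By Remark \ref{gysin} and semisimplicity, $M(1)$ embeds in $H^{m-2}$ of a smooth projective variety.

Suppose that $M(1)\subset H^{m-2}(A',\Q)$ for an abelian variety $A'$. Then $\mathfrak{so}(W)$ is a direct factor of the complexified Lie algebra of the Hodge group of $A'$, compatibly with the Hodge gradings. On the representation of $\mathfrak{so}(W)$ with highest weight $(\lambda_1,\dots,\lambda_m)$, the grading $p-q$ has extreme values $\pm\sum\lambda_i$. So each constituent of $H^1(A',\CC)$ has $\sum\lambda_i\le1$. As $m\ge6$, it is trivial or equal to $W$. Every weight of $H^{m-2}(A',\CC)$ then satisfies $\sum|\lambda_i|\le m-2$, and the weight $(1,\dots,1,-1)$ of $M$ cannot occur.
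\end{proof}

\end{document}
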